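# The singularity conjecture and a dimension gap for random walks on real and complex hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a finitely supported probability measure whose support generates a non-elementary discrete group of isometries of a real or complex hyperbolic space. We prove that the Hausdorff dimension of its hitting measure is strictly smaller than the critical exponent of the group. In particular, the hitting measure is singular with respect to Lebesgue measure. This proves the Kaimanovich–Le Prince singularity conjecture for all discrete subgroups of $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$.

## 1. Introduction

Let $X$ be $\mathbb H^n_{\mathbb R}$, with curvature $-1$, or $\mathbb H^n_{\mathbb C}$, with curvature in $[-4,-1]$, where $n\ge2$. Fix $o\in X$ and give $\partial X$ the visual metric $\rho(\xi,\eta)=e^{-(\xi|\eta)_o}$. Lebesgue measure $\lambda$ on $\partial X$ is Ahlfors regular of dimension $Q=n-1$ in the real case and $Q=2n$ in the complex case. A non-elementary discrete group $\Gamma<\mathrm{Isom}(X)$ has critical exponent $\delta\in(0,Q]$.

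Let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a group. The associated random walk converges to $\partial X$, and the law $\nu$ of its limit is the *hitting measure*. The singularity conjecture of Kaimanovich and Le Prince [KL], in its now standard form for discrete groups, predicts that $\nu\perp\lambda$. It fails without discreteness [BPS, Bou]. It also fails for infinitely supported measures, by Furstenberg's discretization of Brownian motion.

### Previous results

- Non-uniform lattices were treated by Guivarc'h–Le Jan [GL] and, in higher dimensions, by Gekhtman–Tiozzo [GT] and Randecker–Tiozzo [RT].
- Kim and Zimmer [KZ1] proved singularity for groups of infinite covolume. Singularity with respect to Patterson–Sullivan measures is known for several classes of groups that are not convex cocompact [GT, KZ2].
- In September 2026, Bénard [Be] and Kosenko–Tiozzo [KT] independently settled the case of cocompact Fuchsian groups.
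- Bogachev [Bog] extended this to cocompact lattices of $\mathbb H^n_{\mathbb R}$ that contain a convex cocompact codimension-one subgroup, when $\operatorname{supp}\mu$ generates $\Gamma$ as a semigroup. This covers $n=3$. Whether such subgroups always exist is open, for instance for arithmetic lattices of the second type and for trialitarian lattices.

The conjecture thus remained open for $\mathbb H^n_{\mathbb R}$ with $n\ge4$; see [Bog, Sa]. To my knowledge it was not known for any cocompact lattice of $\mathbb H^n_{\mathbb C}$.

### The new result

**Theorem.** *Let $X$ be a real or complex hyperbolic space. Let $\mu$ be a finitely supported probability measure on $\mathrm{Isom}(X)$ whose support generates, as a group, a non-elementary discrete group $\Gamma$ with critical exponent $\delta$. Then*
$$\dim_H\nu:=\inf\{\dim_H E:\nu(E)=1\}<\delta .$$
*In particular, $\nu$ is singular with respect to Lebesgue measure.*

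No symmetry or further generation hypothesis is imposed on $\mu$. If $\Gamma$ is convex cocompact, its Patterson–Sullivan measure is Ahlfors $\delta$-regular, so $\nu$ is singular with respect to that measure too. By Tanaka's formula $\dim_H\nu=\text{entropy}/\text{drift}$ [Ta], the theorem also says that Guivarc'h's inequality, $\text{entropy}\le\delta\cdot\text{drift}$, is always strict here.

The gap may depend on $\mu$. Quaternionic, octonionic and higher-rank spaces are not treated.

### Method

We follow the scheme of Rapaport's dimension gap for continued fractions [Ra], which builds on Kifer–Peres–Weiss [KPW]. There, the Markov property forces a $2\times2$ determinant of cylinder probabilities to vanish, and the Gauss measure violates this identity. Typical points therefore have the wrong statistics along a set of times of positive density. A large deviation count turns this into a loss of dimension.

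Section 3 adapts that count to geodesic rays. It reduces the theorem to showing that the Naïm current of the walk is not a conformal current. Comparing these currents is also the starting point of [KT, Bog].

The new ingredient is the replacement for the $2\times2$ identity. In Section 4 we show that the Markov property and finite range force an upper bound on *large* determinants of the Naïm current. No separating subgroup is needed. Sections 5 and 6 show that conformal currents violate the bound. For complex hyperbolic lattices, the violation we find is by a logarithmic factor.

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line.

### A reduction

Let $\Lambda$ be the limit set of $\Gamma$. Replace $X$ by the smallest totally geodesic subspace whose boundary contains $\Lambda$, and move $o$ into it. This is again a real or complex hyperbolic space. If it is a complex geodesic, rescale it to $\mathbb H^2_{\mathbb R}$, which changes $\delta$ and $\dim_H\nu$ by the same factor. The action of $\Gamma$ remains proper but may have a finite kernel, which is harmless below.

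By Chen–Greenberg [CG, §4.4], the real Zariski closure of the image of $\Gamma$ now contains $\mathrm{Isom}(X)^0$. Hence **we may assume that $\Lambda$ is Zariski dense in the real sphere $\partial X$.**

### Standard facts

Fix a $\Gamma$-conformal probability measure $\sigma$ of dimension $\delta$, based at $o$. Take $\sigma=\lambda$ if $\delta=Q$, and a Patterson measure otherwise. Its support contains $\Lambda$. The measure
$$dm_\sigma=\rho(\xi,\eta)^{-2\delta}\,d\sigma(\xi)\,d\sigma(\eta)$$
on the space $\partial^2X$ of pairs of distinct boundary points is $\Gamma$-invariant. We use the following facts.

**(F1)** [Ka, MT] The walk converges almost surely to $\partial X$, has positive drift, and has a non-atomic hitting measure. The same holds for the reflected walk.

**(F2)** (Shadow lemma [Ro].) Let $O_r(x)$ be the set of endpoints of rays from $o$ that meet the closed ball $B(xo,r)$. For large $r$ we have $\sigma(O_r(x))\ge c_re^{-\delta d(o,xo)}$ for all $x\in\Gamma$. Consequently
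$$\#\{x\in\Gamma:d(o,xo)\le t\}\le Ce^{\delta t}.$$

**(F3)** (Hopf–Tsuji–Sullivan dichotomy [Ro].) Either the conical limit set is $\sigma$-null, or the geodesic flow $g_t$ on $\Gamma\backslash T^1X$ is conservative and ergodic for the measure induced by $m_\sigma\otimes dt$.

### The Naïm current

This construction is classical; see [Si] and [Sa, §3]. Let $\mathbb P_x$ be the law of the two-sided path $w=(w_j)_{j\in\mathbb Z}$ with $w_0=x$ and independent increments $w_{j-1}^{-1}w_j$ of law $\mu$. We omit the subscript when $x=\mathrm{id}$. By (F1), the limits $w_\pm=\lim_{j\to\pm\infty}w_jo$ exist and are distinct almost surely.

The measure $\mathbf P=\sum_x\mathbb P_x$ is invariant under the time shift $S$. Restricting it to a fundamental domain for $S$ gives a measure $\mathbf I$ on paths modulo shift. One such domain consists of the paths for which $d(o,w_jo)$ first attains its minimum at $j=0$. By shift invariance, $\mathbf I$ does not depend on the domain, and
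$$\int\psi\,d\mathbf P=\int\sum_{j\in\mathbb Z}\psi\circ S^j\,d\mathbf I\qquad(\psi\in L^1(\mathbf P)).\tag{1}$$
The *Naïm current* $m$ is the image of $\mathbf I$ under $w\mapsto(w_-,w_+)$. It is a nonzero $\Gamma$-invariant measure on $\partial^2X$.

### An occupation estimate

For $o_1,o_2\in X$, possibly equal, and $x\in\Gamma$, put
$$H(x)=\tfrac12\big(d(xo,o_1)+d(xo,o_2)-d(o_1,o_2)\big).$$
By hyperbolicity, $H(x)\le d(xo,[o_1,o_2])\le H(x)+C$. For $t\in\mathbb R$ let
$$Z_t^\pm=\sum_{j\ge0}e^{t-H(w_{\pm j})}\,\mathbf 1_{\{H(w_{\pm j})\ge t\}}.$$

**Lemma 1.** *There is $J\ge1$ such that*
$$\mathbb E\big[d(z,w_{\pm J}o)-d(z,o)\big]\ge1\quad\text{for all }z\in X.\tag{2}$$
*Moreover, there is $c_0>0$ such that $\mathbb E_x\exp(2c_0Z_t^\pm)\le2$ for all $x,t,o_1,o_2$.*

*Proof.* We treat the forward walk; the backward walk is identical. First,
$$\sup_z\mathbb P\big((z|w_Jo)_o>\sqrt J\big)\to0\quad\text{as }J\to\infty .$$
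Otherwise there are $J_i\to\infty$ and $z_i\to\zeta\in\partial X$ for which these probabilities stay bounded below. With positive probability infinitely many of the events occur, and then $w_+=\zeta$. This contradicts (F1).

Since $(z|w_Jo)_o\le CJ$, its expectation is $o(J)$ uniformly in $z$. The identity
$$d(z,w_Jo)-d(z,o)=d(o,w_Jo)-2(z|w_Jo)_o$$
and positivity of the drift give (2) for all large $J$.

By (2), $H(w_{iJ})-i$ is a submartingale with bounded increments. Azuma's inequality gives $\mathbb P_x(H(w_j)\le H(x)+1)\le Ce^{-cj}$. Applying this at the first visit to a shell $\{t\le H<t+1\}$ shows that the expected number of visits to any such shell is uniformly bounded. Thus $\mathbb E_xZ_t^+\le C'$ uniformly.

We finish with Khas'minskii's argument. Expand $(Z_t^+)^k$, order the $k$ times, and apply the Markov property. This gives $\mathbb E_x(Z_t^+)^k\le k!\,C'^k$, so $c_0=1/(4C')$ works. ∎

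## 3. From currents to a dimension gap

**Proposition 2.** *If $m$ is not a positive multiple of $m_\sigma$, then $\dim_H\nu<\delta$.*

*Proof.* For real $f\in C_c(T^1X)$, let $F=\sum_{x\in\Gamma}f\circ x$. This function is bounded and uniformly continuous. Let $\hat f(\xi,\eta)$ be the integral of $f$ along the geodesic from $\xi$ to $\eta$. Every real function in $C_c(\partial^2X)$ has this form. Let $A_T(\eta)$ be the average of $F$ over the time interval $[0,T]$ of the ray from $o$ to $\eta$. The limit of such averages, if it exists, is the same for all rays ending at $\eta$.

**Step 1: statistics of typical rays.** By (F3) and Birkhoff's theorem, there is $c_\sigma\ge0$, independent of $f$, such that
$$A_T(\eta)\to c_\sigma\int\hat f\,dm_\sigma\quad\text{for }\sigma\text{-a.e. }\eta.\tag{3}$$
Here $c_\sigma=0$ in the non-conical case and in the case of infinite total mass.

Let $v(w)$ be the unit vector tangent to the geodesic from $w_-$ to $w_+$ and based on the horosphere about $w_+$ through $w_0o$. Then $v(Sw)=g_{\tau(w)}v(w)$, where
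$$\tau(w)=\lim_{z\to w_+}\big(d(z,w_0o)-d(z,w_1o)\big)$$
is a bounded function of the increments. Put $\ell=\mathbb E\tau$. Under $\mathbb P$,
$$\sum_{j=0}^{J-1}\tau(S^jw)=\lim_{z\to w_J^{-1}w_+}\big(d(z,w_J^{-1}o)-d(z,o)\big).$$
The point $w_J^{-1}w_+$ is independent of $w_J$, so (2) gives $\ell>0$.

For a bounded Borel function $\psi$ on $T^1X$, put $I_\psi(w)=\int_0^{\tau(w)}\psi(g_tv(w))\,dt$. If $\psi$ is $\Gamma$-invariant, the ergodic theorem for the increments gives
$$\frac1T\int_0^T\psi(g_tv(w))\,dt\to\frac{\mathbb EI_\psi}{\ell}\quad\text{almost surely}.\tag{4}$$
The function $I_f$ is $\mathbf P$-integrable, because $\tau$ and $\sum_x|f\circ x|$ are bounded. Also $\sum_jI_f(S^jw)=\hat f(w_-,w_+)$. By (1), $\hat f$ is $m$-integrable, so $m$ is a Radon measure, and
$$\mathbb EI_F=\int I_f\,d\mathbf P=\int\hat f\,dm .$$
Therefore
$$A_T(\eta)\to\ell^{-1}\int\hat f\,dm\quad\text{for }\nu\text{-a.e. }\eta.\tag{5}$$

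Call an integer $t\ge0$ *$r$-near* for $\eta$ if the ray from $o$ to $\eta$ is within distance $r$ of $\Gamma o$ at time $t$. Apply (4) to the indicators of larger and larger neighbourhoods of $\Gamma o$. By dominated convergence the limits tend to $1$. So for each $a>0$ and all large $r$, the $r$-near times have lower density at least $1-a$, for $\nu$-a.e. $\eta$.

**Step 2: marked times.** By hypothesis, and since $m\ne0$, we can choose $f$ so that the limits in (3) and (5) differ. After scaling $f$, they equal $b-2$ and $b+1$ respectively, for some $b$. Put $a=1/(8\|F\|_\infty)$. Fix $r$ as in Step 1, and large enough for (F2).

Let $T$ be a large integer. Call an integer $t$ *marked* for $\eta$ if both $t$ and $t+T$ are $r$-near and the average of $F$ along the ray over $[t,t+T]$ exceeds $b$.

For $\nu$-a.e. $\eta$, these window averages have Cesàro limit $b+1$ in $t$. They are at most $\|F\|_\infty$, and $|b|\le\|F\|_\infty$, so they exceed $b$ on a set of lower density at least $4a$. Hence the marked times have lower density at least $2a$.

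Let $E_K$ be the set of $\eta$ for which there is $t_0\in\{0,\dots,T-1\}$ such that at least $aK$ of the times $t_j=t_0+jT$, $0\le j<K$, are marked. We have shown that $\nu(\liminf_KE_K)=1$.

**Step 3: counting.** For $\eta\in E_K$, record $t_0$, the set $I\subset\{0,\dots,K\}$ of indices of $r$-near times, and the set of marked indices $j<K$. There are at most $T4^{K+1}$ possible records. For $j\in I$ choose $x_j\in\Gamma$ with $x_jo$ within $r$ of the ray at time $t_j$. We count the possible sequences $(x_j)$ for a fixed record, with constants independent of $T$ and $K$.

By (F2), the first $x_j$ has at most $Ce^{\delta t_j}$ possible values. For consecutive $j<j'$ in $I$, the element $x_j^{-1}x_{j'}$ has at most $Ce^{\delta(j'-j)T}$ possible values.

Suppose $j$ is marked, and put $x=x_j^{-1}x_{j+1}$. There is a segment of length $T$ from $B(o,r)$ to $B(xo,r)$ with $F$-average greater than $b$. Its endpoints are within $5r$ of those of the initial length-$T$ segment of any ray from $o$ into $O_r(x)$. Away from their ends, two such segments are exponentially close after a bounded time shift. Their $F$-averages therefore differ by $o(1)$ as $T\to\infty$. For large $T$ we obtain
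$$O_r(x)\subset\{A_T>b-1\}.$$
These shadows have bounded overlap, since $|d(o,xo)-T|\le2r$. By (F2), $x$ has at most $C\theta_Te^{\delta T}$ possible values, where
$$\theta_T=\sigma\{A_T>b-1\}\longrightarrow0$$
by (3).

Let $i=\max I$, so that $aK\le i\le K$. The points with a given record are covered by at most $C^{K+1}\theta_T^{aK}e^{\delta(i+1)T}$ shadows $O_r(x_i)$, each of diameter at most $Ce^{-iT}$. Summing over records gives a cover of $E_K$ by sets of diameter at most $Ce^{-aKT}$ with
$$\sum(\operatorname{diam})^{\delta-1/T}\le C_T\,(4eC\theta_T^a)^K .$$
Fix a large $T>1/\delta$ with $4eC\theta_T^a<1$, and let $K\to\infty$. Then $\dim_H(\liminf E_K)\le\delta-1/T$. ∎

## 4. A determinant bound for finite range walks

We conjugate by an exponential weight, as in the Combes–Thomas method, but allow the weight to vary rapidly on a finite set.

**Proposition 3.** *Let $o_1,o_2\in X$, $R\ge2$ and $V(x)=Re^{-H(x)}$. Let $u:X\cup\partial X\to\mathbb R$ be continuous, with*
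$$|u(x\gamma o)-u(xo)|\le V(x)\qquad\big(x\in\Gamma,\ \gamma\in(\operatorname{supp}\mu)^{\pm1}\big).\tag{6}$$
*Put $\Delta(\xi,\eta)=u(\eta)-u(\xi)$. Let $a_1,\dots,a_N,b_1,\dots,b_N$ be complex Borel functions on $\partial X$ with $\sum_i|a_i|\le1$ and $\sum_i|b_i|\le1$. Define*
$$M_{ij}=\int a_i(\xi)\,b_j(\eta)\,e^{\Delta}\,\mathbf 1_{\{\Delta\ge1\}}\,dm .$$
*Then*
$$\log|\det M|\le C\sum_{x\in\Gamma}\min\{V(x),V(x)^{Q+1}\},$$
*where $C$ depends only on $X$, $o$ and $\mu$.*

*Proof.* For a finite matrix $A$, let $\mathcal L(A)$ be the logarithm of the sum of the absolute values of all its minors, including the empty minor $1$. Then:

- $\mathcal L(AA')\le\mathcal L(A)+\mathcal L(A')$, by the Cauchy–Binet formula.
- $\mathcal L(A+A')\le\mathcal L(A)+\mathcal L(A')$, by multilinearity and Laplace expansion.
- $\mathcal L(A)\le\sum_i\log(1+\sum_j|A_{ij}|)$, by expanding each minor. The same holds for columns.
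- $\mathcal L(A^{-1})=\mathcal L(A)-\log|\det A|$ for invertible $A$, by Jacobi's complementary minor formula.

Let $B=\{x:V(x)>c_0\}$, a finite set. Write $m=m_1+m_0$, where $m_1$ comes from the paths that visit $B$ and $m_0$ from those that avoid it.

**Paths that visit $B$.** For $x\in B$ put
$$\alpha_x=\mathbb P_x(w_-\in\cdot\,,\ w_j\notin B\ \ \forall j<0),\qquad\beta_x=\mathbb P_x(w_+\in\cdot\,,\ w_j\notin B\ \ \forall j>0).$$
Let $G(x,y)=\sum_{j\ge0}\mathbb P_x(w_j=y)$, which is finite by transience. Put the first visit to $B$ at time $0$ and decompose at the last visit. This gives
$$m_1=\sum_{x,y\in B}G(x,y)\,\alpha_x\otimes\beta_y,\qquad m_1(\partial^2X)\le|B|.$$

Let $\Pi(x,y)$ be the probability that the walk from $x\in B$ returns to $B$ and that its first return is at $y$. Then $G|_{B\times B}=\sum_{j\ge0}\Pi^j=(I-\Pi)^{-1}$. Hence
$$-\log\det(I-\Pi)=\sum_{j\ge1}\frac{\operatorname{tr}\Pi^j}{j}\le G(\mathrm{id},\mathrm{id})\,|B|.\tag{7}$$
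Define
$$\Pi^u(x,y)=e^{u(yo)-u(xo)}\Pi(x,y),\qquad A_{ix}=\int a_i\,e^{u(xo)-u}\,d\alpha_x,\qquad A'_{yj}=\int b_j\,e^{u-u(yo)}\,d\beta_y .$$
Then
$$M':=\Big[\int a_i(\xi)b_j(\eta)e^\Delta\,dm_1\Big]_{ij}=A\,(I-\Pi^u)^{-1}A'.$$

Consider a forward or backward path from $x\in B$, run until it returns to $B$, or forever if it does not return. By (6), the total variation of $u$ along it is at most $V(x)+c_0Z_t^\pm$, where $t=\log(R/c_0)$. By Lemma 1, column $x$ of $A$, row $x$ of $A'$ and row $x$ of $\Pi^u$ each have $\ell^1$-norm at most $2e^{V(x)}$.

Since $\Pi^u$ is conjugate to $\Pi$, we have $\det(I-\Pi^u)=\det(I-\Pi)$. The properties of $\mathcal L$ and (7) now give
$$\mathcal L(M')\le3\sum_{x\in B}\big(V(x)+\log4\big)+C|B|.\tag{8}$$

**Paths that avoid $B$.** Put the first minimum of $H$ along the path at time $0$, and let $x=w_0\notin B$. Then $\Delta(w_-,w_+)\le V(x)Z$, where $Z=Z^+_{H(x)}+Z^-_{H(x)}$. As $V(x)\le c_0$,
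$$e^\Delta\mathbf 1_{\{\Delta\ge1\}}\le e^{c_0Z}\mathbf 1_{\{Z\ge1/V(x)\}}\le e^{2c_0Z}e^{-c_0/V(x)}.$$
Past and future are independent under $\mathbb P_x$, so Lemma 1 gives
$$\int e^\Delta\mathbf 1_{\{\Delta\ge1\}}\,dm_0\le4\sum_{x\notin B}e^{-c_0/V(x)}.$$

**Conclusion.** The entries of $M-M'$ are the integrals of $a_i(\xi)b_j(\eta)$ against the signed measure
$$e^\Delta\mathbf 1_{\{\Delta\ge1\}}m_0-e^\Delta\mathbf 1_{\{\Delta<1\}}m_1 .$$
Therefore
$$\mathcal L(M-M')\le\sum_{i,j}|M_{ij}-M'_{ij}|\le4\sum_{x\notin B}e^{-c_0/V(x)}+e|B|.\tag{9}$$
Now add (8) and (9). We have $V>c_0$ on $B$, while $V\le c_0$ and $e^{-c_0/V}\le CV^{Q+1}$ off $B$. Since $\log|\det M|\le\mathcal L(M)$, the proposition follows. ∎

Suppose that $[o_1,o_2]$ lies in a fixed bounded neighbourhood of $\Gamma o$. Then (F2) gives $\#\{H\le t\}\le C(1+d(o_1,o_2))e^{\delta t}$. Summing over shells, the bound becomes
$$\log|\det M|\le C\big(1+d(o_1,o_2)\big)\,\Phi(R),\qquad\Phi(R)=\begin{cases}R^\delta,&\delta>1,\\ R\log R,&\delta\le1.\end{cases}\tag{10}$$
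The right side does not depend on the size of $M$.

## 5. The real case, and the complex case with $\delta<2n$

We use M. Riesz's formula for the Laplace transform on the Lorentz cone. For $s>\max(0,p/2-1)$ and $z=(z_1,z')\in\mathbb R^p$ with $z_1>0$,
$$|z|^{-2s}=c_{p,s}\int_{\omega_1>|\omega'|}e^{-z_1\omega_1+\mathrm i z'\cdot\omega'}\,(\omega_1^2-|\omega'|^2)^{s-p/2}\,d\omega,\qquad c_{p,s}>0.\tag{11}$$
Indeed, with a real vector $y$, $|y|<z_1$, in place of $\mathrm iz'$, Lorentz invariance and homogeneity show that the integral is a constant times $(z_1^2-|y|^2)^{-s}$. Analytic continuation gives (11). By uniqueness of Fourier–Laplace transforms, no nonzero constant coefficient differential operator annihilates $|z|^{-2s}$ for these $s$.

Choose a loxodromic $\gamma\in\Gamma$ acting by an element of $\mathrm{Isom}(X)^0$, with translation length $L$. Use the standard coordinates $\partial X=\mathcal N\cup\{\infty\}$, with attracting point $0$ and repelling point $\infty$.

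- In the real case, $\mathcal N=\mathbb R^p$ with $p=n-1$. The norm is Euclidean, and $D_\varepsilon z=\varepsilon z$.
- In the complex case, $\mathcal N=\mathbb C^{n-1}\times\mathbb R$ is the Heisenberg group, and we put $p=2n-2$. Here
$$(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}\langle z,z'\rangle),$$
$$\|(z,t)\|=(|z|^4+t^2)^{1/4},\qquad D_\varepsilon(z,t)=(\varepsilon z,\varepsilon^2t).$$

In these coordinates $\gamma=D_{e^{-L}}U$, with $U$ an orthogonal or unitary rotation. Put $\Theta=\|\cdot\|^{-2\delta}$. On $\mathcal N\times\mathcal N$ we have
$$dm_\sigma=\Theta(\xi^{-1}\eta)\,d\sigma'(\xi)\,d\sigma'(\eta),$$
where $\sigma'$ has a positive continuous density with respect to $\sigma|_{\mathcal N}$ and satisfies $\sigma'(\gamma E)=e^{-\delta L}\sigma'(E)$. The coordinates are birational, so no nonzero polynomial vanishes on $\Lambda\setminus\{0,\infty\}$.

Let $\mathcal U_j$ be the space of complex right-invariant differential operators on $\mathcal N$ that are homogeneous of degree $j$ for the dilations $D_\varepsilon$. Put $N_k=\sum_{j\le k}\dim(\mathcal U_j\Theta)$.

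**Lemma 4.** *Suppose that $X$ is real or that $\delta<2n$. There is an integer $a\ge1$ with $a>\delta-1$ such that $N_k\ge ck^a$ for all $k$.*

*Proof.* *Real case.* Here $\delta\le p$. If $\delta>p/2-1$, then $P\mapsto P\Theta$ is injective by (11), and we take $a=p$. Otherwise take $a=\lfloor p/2\rfloor$, and pair $2a$ real coordinates into complex ones $z_1,\dots,z_a$. The derivatives
$$\partial_z^\alpha\Theta=c_\alpha\bar z^\alpha\|\cdot\|^{-2|\alpha|}\,\Theta,\qquad c_\alpha\ne0,$$
are linearly independent.

*Complex case, $\delta\le n-1$.* The right-invariant fields $W_j=\partial_{z_j}-\mathrm i\bar z_j\partial_t$ satisfy
$$W^\alpha\Theta=c_\alpha\bar z^\alpha(|z|^2+\mathrm it)^{-|\alpha|}\,\Theta,\qquad c_\alpha\ne0.$$
These functions are linearly independent, so we take $a=n-1$.

*Complex case, $n-1<\delta<2n$.* We show that $P\mapsto P\Theta$ is injective on each $\mathcal U_j$, which gives $a=2n-1$. Suppose $P\ne0$ and $P\Theta=0$. Expand $P$ in ordered monomials in the horizontal fields and the central field $\partial_t$. Write $P=\partial_t^bP'$, where $P'$ contains a monomial free of $\partial_t$.

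For $z\ne0$, the function $P'\Theta(z,\cdot)$ is a polynomial that tends to $0$ at infinity. So $P'\Theta=0$. Now integrate in $t$, which is legitimate because $\delta>1$. Integration kills $\partial_t$ and turns the horizontal fields into the coordinate derivatives of $\mathbb R^p$. Also
$$\int\Theta(z,t)\,dt=c\,|z|^{-2(\delta-1)}.$$
Thus a nonzero constant coefficient operator annihilates $|z|^{-2(\delta-1)}$. This contradicts (11), since $\delta-1>p/2-1\ge0$. ∎

**Proposition 5.** *If $X$ is real or $\delta<2n$, then $m$ is not a positive multiple of $m_\sigma$.*

*Proof.* Suppose it is, and absorb the constant into $\sigma'$. Fix $k\ge1$ and let $N=N_k$.

Expand $\Theta(\xi^{-1}\eta)$ in a Taylor series at $\xi=0$. The coefficients of the monomials of weighted degree $j$ span $\mathcal U_j\Theta$. Writing each homogeneous term as a sum of the least possible number of products gives
$$\Theta\big((D_\varepsilon\xi)^{-1}\eta\big)=\sum_{i=1}^N\varepsilon^{d_i}P_i(\xi)F_i(\eta)+O(\varepsilon^{k+1}),\qquad d_i\le k,$$
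locally uniformly for $\xi\in\mathcal N$ and $\eta\ne0$. The polynomials $P_i$ are linearly independent, and so are the functions $F_i$. Within one degree this follows from minimality, and different degrees are separated by homogeneity.

The quotients $F_i/\Theta$ are rational. By Zariski density, both families remain independent on $\operatorname{supp}\sigma'\setminus\{0\}$. So there are $a_i,b_i\in C_c(\mathcal N\setminus\{0\})$ and $\kappa>0$ with
$$\sum_i|a_i|\le1,\qquad\sum_i|b_i|\le1,\qquad\int a_iP_j\,d\sigma'=\int b_iF_j\,d\sigma'=\kappa\,\mathbf 1_{\{i=j\}}.$$

Let $t\to\infty$ along integers for which $U^t\to\mathrm{id}$, and put $\varepsilon=e^{-tL}$. Then
$$M^0_{ij}:=\int a_i(\gamma^{-t}\xi)\,b_j(\eta)\,dm=\varepsilon^{\delta+d_j}\big(\kappa^2\mathbf 1_{\{i=j\}}+o(1)\big).$$
Hence
$$\log|\det M^0|\ge-N(\delta+k)\,tL-O(1).\tag{12}$$
In this proof, $O(1)$ means bounded as $t\to\infty$ with $k$ fixed.

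Fix $o_1$ on the axis of $\gamma$ and put $o_2=\gamma^to_1$. Let $\pi$ be the nearest point projection to $[o_1,o_2]$, extended continuously to $\partial X$. Put
$$R=2(\delta+k),\qquad u=R\,d\big(o_2,\pi(\cdot)\big).$$
Since the curvature is at most $-1$, the projection contracts lengths by a factor $O(e^{-d})$ at distance $d$ from the segment. So (6) holds with $CR$ in place of $R$.

On $\gamma^t\operatorname{supp}a_i$ we have $u\le u^-$, and on $\operatorname{supp}b_j$ we have $u\ge u^+$, for numbers $u^-=O(1)$ and $u^+=RtL-O(1)$. Apply Proposition 3 to the functions $(a_i\circ\gamma^{-t})e^{u-u^-}$ and $b_je^{u^+-u}$. For large $t$ the resulting matrix is $e^{u^+-u^-}M^0$. By (10) and (12),
$$N(R-\delta-k)\,tL\le C\,tL\,\Phi(R)+O(1),$$
with $C$ independent of $k$ and $t$. Letting $t\to\infty$ gives $N_k\le C\Phi(R)/R$.

Thus $N_k=O(k^{\delta-1})$ if $\delta>1$, and $N_k=O(\log k)$ if $\delta\le1$. Both contradict Lemma 4. ∎

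## 6. The complex case with $\delta=2n$

Now $N_k$ has order $k^{2n-1}=k^{\delta-1}$, and the preceding argument gives no contradiction. We gain a logarithm by using many scales at once. The scales are made exactly orthogonal by giving them different frequencies along the Hopf circles $\{e^{\mathrm i\theta}\xi\}$.

Use the unit ball model in $\mathbb C^n$, with $o=0$. Then $\sigma=\lambda$, and $m_\sigma$ is a constant multiple of
$$|1-\langle\xi,\eta\rangle|^{-2n}\,d\lambda(\xi)\,d\lambda(\eta).\tag{13}$$
Put $p=2n-2$ and $s=2n-1$. Identify $\mathbb C^{n-1}$ with $\mathbb R^p$ so that the first real coordinate is $\operatorname{Re}z_1$. Let $r=1/(100p)$ and $E=[-3r,3r]^p$.

We twice use the following case of the two-constants theorem, which comes from the subharmonicity of $\log|g|$ on the disc slit along $[1,2]$.

**(TC)** If $g$ is holomorphic near $\{|\tau|\le3\}$, $|g|\le e^K$ there, and $\max(|g(0)|,|g(\mathrm i)|)\ge e^{-K}$, then $\max_{[1,2]}|g|\ge e^{-CK}$ for an absolute constant $C$.

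### One block

**Lemma 6.** *For $k\ge1$ and $N=\binom{k+p}{p}$, there are $x_1,\dots,x_N\in E$ and $y_1,\dots,y_N\in e_1+E$ such that*
$$\big|\det\big[\,|x_i-y_j|^{-2s}\big]\big|\ge e^{-CkN},$$
*where $C$ depends only on $n$.*

*Proof.* Consider
$$\Psi(x,y)=\Big(1+2\,e_1\cdot(y-x)+(y-x)\cdot(y-x)\Big)^{-s}=\sum_{\alpha,\beta}c_{\alpha\beta}\,x^\alpha y^\beta ,$$
with the bilinear dot product. For real arguments it equals $|e_1+y-x|^{-2s}$. It is holomorphic and bounded by $2^s$ when all coordinates have modulus at most $4r$. The coefficients $c_{\alpha\beta}$ are integers, because $s$ is an integer.

By (11), after multiplying rows and columns by nonzero scalars, the matrix $(c_{\alpha\beta})_{|\alpha|,|\beta|\le k}$ becomes the Gram matrix of the monomials $\omega^\alpha$ for the measure $e^{-\omega_1}(\omega_1^2-|\omega'|^2)^{s-p/2}d\omega$ on the cone. So its determinant is a nonzero integer.

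Enumerate the multi-indices as $\alpha_1,\dots,\alpha_N$. This integer is the coefficient of $\prod_ix_i^{\alpha_i}y_i^{\alpha_i}$ in the function $\mathcal D=\det[\Psi(x_i,y_j)]$ of $2pN$ complex variables. By Cauchy's inequality, $|\mathcal D|\ge r^{2kN}$ at some point $v+\mathrm iv'$ of the closed polydisc of radius $r$, with $v,v'$ real.

The function $g(\tau)=\mathcal D(v+\tau v')$ is bounded by $N!\,2^{sN}\le e^{CkN}$ for $|\tau|\le3$. By (TC), $|g(\tau)|\ge e^{-CkN}$ for some $\tau\in[1,2]$. The coordinates of $v+\tau v'$ lie in $[-3r,3r]$. Translating the $y_j$ by $e_1$ gives the required points. ∎

For $\xi,\eta$ on the unit sphere put $\zeta=\langle\xi,\eta\rangle$ and $q=1-|\zeta|^2$. The quantity $\sqrt q$ is the chordal distance between their images in $\mathbb{CP}^{n-1}$. For $q>0$ and an integer $l\ge1$ define
$$K_l(\xi,\eta)=\frac1{2\pi}\int_0^{2\pi}|1-e^{\mathrm i\theta}\zeta|^{-2n}e^{-\mathrm il\theta}\,d\theta=\zeta^l\sum_{j\ge0}\binom{j+l+n-1}{n-1}\binom{j+n-1}{n-1}|\zeta|^{2j}.$$
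This kernel is $U(n)$-invariant. Insert Vandermonde's identity $\binom{j+l+n-1}{n-1}=\sum_i\binom ji\binom{l+n-1}{n-1-i}$, and sum over $j$ using the derivatives of $(1-x)^{-n}$. The result is
$$K_l=\frac{\zeta^l}{q^{s}}\sum_{i=0}^{n-1}\binom{l+n-1}{n-1-i}\binom{n-1+i}{i}(1-q)^i\,q^{\,n-1-i}.\tag{14}$$
The sum in (14) is a polynomial in $q$. It equals $\binom{2n-2}{n-1}$ at $q=0$, and is $O((1+l|q|)^{n-1})$ for complex $|q|\le1$.

Let $\iota(z)=(z,1)/\sqrt{1+|z|^2}$ for $z\in\mathbb C^{n-1}$.

**Lemma 7.** *There are $\varepsilon_0,C_1>0$, depending only on $n$, with the following property. Let $k,l\ge1$ be integers, $0<\varepsilon\le\varepsilon_0$ and $l\varepsilon^2\le k$. Let $x_i,y_j$ be the points of Lemma 6. Then for some $t\in[\varepsilon,2\varepsilon]$, the matrix $[K_l(\iota(tx_i),\iota(ty_j))]$ has at least $N/2$ singular values that are at least $e^{-C_1k}$.*

*Proof.* For $x\in E$, $y\in e_1+E$ and real $t$, the pair $\iota(tx),\iota(ty)$ has
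$$\zeta=\frac{1+t^2\langle x,y\rangle}{\sqrt{(1+t^2|x|^2)(1+t^2|y|^2)}},\qquad q=t^2\,\frac{|x-y|^2+t^2\big(|x|^2|y|^2-|\langle x,y\rangle|^2\big)}{(1+t^2|x|^2)(1+t^2|y|^2)}.$$
If $\varepsilon_0$ is small, these expressions extend holomorphically to complex $|t|\le3\varepsilon$. There $\zeta=1+O(\varepsilon^2)$ and $q/t^2=|x-y|^2+O(\varepsilon^2)$, with $|x-y|\ge1/2$.

By (14), the matrix
$$Y(t)=\big[t^{2s}K_l(\iota(tx_i),\iota(ty_j))\big]$$
extends holomorphically to this disc. Its entries are bounded by $e^{Ck}$, because $l\varepsilon^2\le k$. Moreover
$$Y(0)=\binom{2n-2}{n-1}\big[\,|x_i-y_j|^{-2s}\big].$$
Apply Lemma 6 and (TC) to $\det Y(\varepsilon\tau)$. We get $|\det Y(t)|\ge e^{-CkN}$ for some $t\in[\varepsilon,2\varepsilon]$.

All singular values of $Y(t)$ are at most $Ne^{Ck}\le e^{C'k}$. So for $C_1$ large enough, at least half of them are at least $e^{-C_1k}$. Dividing by $t^{2s}\le1$ can only increase them. ∎

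### Many blocks and many frequencies

**Proposition 8.** *If $X=\mathbb H^n_{\mathbb C}$ and $\delta=2n$, then $m$ is not a positive multiple of $m_\sigma$.*

*Proof.* Suppose it is. Rescale $\lambda$ so that $m$ equals (13). On the closed ball put
$$\varphi(z)=\operatorname{Re}(z_1\bar z_n),\qquad u=AR\,\varphi .$$
The constant $A\ge6$ will be fixed below, and then $R\to\infty$. Note that $u(e^{\mathrm i\theta}z)=u(z)$.

The hyperbolic length element is at least $\cosh d(o,z)\,|dz|$, and $\varphi$ is Lipschitz for the Euclidean metric. So (6) holds with $o_1=o_2=o$ and with $CAR$ in place of $R$. By (10), every matrix $M$ as in Proposition 3 satisfies
$$\log|\det M|\le C(AR)^{2n}.\tag{15}$$
We construct one with $\log|\det M|\ge cR^{2n}\log R$. All constants below are independent of $A$, $R$ and $l$.

**Step 1: the blocks at one frequency.** For each integer $l\in[R^{5/4},R^{3/2}]$ put
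$$\varepsilon=R/l,\qquad k=\lceil R^2/l\rceil,\qquad h=e^{-(C_1+1)k}.$$
Then
$$R^{-1/2}\le\varepsilon\le R^{-1/4},\qquad R^{1/2}\le k\le R,\qquad k/2\le l\varepsilon^2=R\varepsilon\le k .$$
In particular, every fixed power of $R$ is $o(e^k)$, uniformly in $l$.

Take $t$ from Lemma 7. For $U\in U(n)$, the *block* of $U$ consists of the *sources* $U\iota(tx_i)$ and the *sinks* $U\iota(ty_j)$. Their images in $\mathbb{CP}^{n-1}$ lie within $4\varepsilon$ of that of $U\iota(0)$.

Put $D=2\sqrt{C_1+1}$. Since $\mathbb{CP}^{n-1}$ has real dimension $p$, we can choose between $c\varepsilon^{-p}$ and $C\varepsilon^{-p}$ matrices $U$ in a fixed small neighbourhood of the identity, with the images of the points $U\iota(0)$ being $(D+10)\varepsilon$-separated.

Surround each source and each sink by a spherical cap of radius $h$. For large $R$, the following hold.

(a) Between caps in different blocks, $q\ge D^2\varepsilon^2$.

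(b) Between a source cap and a sink cap in the same block, $q\ge c\varepsilon^2$.

(c) In each block, let $u^-$ be the supremum of $u$ on the source caps and $u^+$ its infimum on the sink caps. Then $u^+-u^-\ge AR\varepsilon/3\ge Ak/6$.

For (c), note that $\varphi(\iota(z))=\operatorname{Re}z_1/(1+|z|^2)$. Hence, for $x\in E$ and $y\in e_1+E$,
$$\varphi(U\iota(ty))-\varphi(U\iota(tx))=t\,e_1\cdot(y-x)+O\big(t\|U-I\|+t^2\big)\ge\varepsilon/2 .$$
Passing to the caps changes this by $O(h)=o(\varepsilon)$.

**Step 2: the matrix at one frequency.** Apply the singular value decomposition to the matrix of Lemma 7. In each block it gives $\lceil N/2\rceil$ complex measures on the sources, and as many on the sinks, each of total variation at most $N$. Their pairings against $K_l$ form a diagonal matrix with diagonal entries at least $e^{-C_1k}$.

Replace each unit point mass by the indicator of its cap, normalized to have $\lambda$-integral $1$. Collecting all blocks gives functions $\chi_i$ on source caps and $\chi_i'$ on sink caps, for $1\le i\le n_l$. We index them so that $\chi_i$ and $\chi_i'$ come from a matching pair in the same block. We have
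$$cR^p\le c(k/\varepsilon)^p\le n_l\le R^C,\qquad\|\chi_i\|_\infty,\ \|\chi_i'\|_\infty\le R^Ch^{-(2n-1)}.$$
Define
$$M^{(l)}_{ij}=\iint\chi_i(\xi)\,\chi'_j(\eta)\,K_l(\xi,\eta)\,\mathbf 1_{\{\Delta\ge1\}}\,d\lambda\,d\lambda .$$

Within a block the indicator equals $1$, by (c). By (b) and (14), the first derivatives of $K_l$ there are at most $R^C$. So replacing points by caps changes each entry by at most $R^Ch$. Between different blocks, (a) and (14) give
$$|K_l|\le R^Ce^{-lq/2}\le R^Ce^{-D^2k/4}=R^Ch .$$
Thus $M^{(l)}$ is within operator norm $R^Ch\le\frac12e^{-C_1k}$ of a diagonal matrix with diagonal entries at least $e^{-C_1k}$. Hence
$$|\det M^{(l)}|\ge\big(\tfrac12e^{-C_1k}\big)^{n_l}.\tag{16}$$

**Step 3: all frequencies together.** Let $u_i^\pm$ be the numbers in (c) for the block of index $i$. Put $\kappa_l=e^{-k}h^{2n-1}$, and define
$$a_{l,i}(\xi)=\kappa_l\,e^{u(\xi)-u_i^-}\,\frac1{2\pi}\int_0^{2\pi}\chi_i(e^{-\mathrm i\theta}\xi)\,e^{-\mathrm il\theta}\,d\theta,$$
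$$b_{l,j}(\eta)=\kappa_l\,e^{u_j^+-u(\eta)}\,\frac1{2\pi}\int_0^{2\pi}\chi'_j(e^{-\mathrm i\theta}\eta)\,e^{\mathrm il\theta}\,d\theta .$$
Since $u$ is constant on Hopf circles, the exponential factors are at most $1$ on the supports. There are at most $R^C$ of these functions, each bounded by $R^Ce^{-\sqrt R}$. So for large $R$ they satisfy the hypotheses of Proposition 3. Let $M$ be the resulting matrix.

The weight $e^\Delta\mathbf 1_{\{\Delta\ge1\}}$ is invariant under independent Hopf rotations of $\xi$ and $\eta$, and it vanishes near $\{q=0\}$. The kernel (13) is invariant under simultaneous rotations. By orthogonality of characters, entries of $M$ with different frequencies vanish. The entries at frequency $l$ are
$$\kappa_l^2\,e^{u_j^+-u_i^-}M^{(l)}_{ij}.$$
By (c) and (16), there is $C_2$, depending only on $n$, such that
$$\log|\det M|\ge\sum_l n_l\,\Big(\frac A6-C_2\Big)\Big\lceil\frac{R^2}{l}\Big\rceil .$$
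Fix $A=6(C_2+1)$. Since $p+2=2n$, we obtain
$$\log|\det M|\ge cR^{2n}\sum_{R^{5/4}\le l\le R^{3/2}}\frac1l\ge c'R^{2n}\log R .$$
This contradicts (15) for large $R$. ∎

## 7. Proof of the theorem

Make the reduction of Section 2. Propositions 5 and 8 together show that $m$ is never a positive multiple of $m_\sigma$. Proposition 2 then gives $\dim_H\nu<\delta$.

In the original space, $\nu$ is therefore carried by a set of Hausdorff dimension less than $Q$. Such a set is Lebesgue null, so $\nu\perp\lambda$. ∎

## References

[BPS] B. Bárány, M. Pollicott, K. Simon, *Stationary measures for projective transformations: the Blackwell and Furstenberg measures*, J. Stat. Phys. 148 (2012).

[Be] T. Bénard, *Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$*, arXiv:2609.17506.

[Bog] N. Bogachev, *Singularity of harmonic measures for hyperbolic lattices*, arXiv:2609.40357.

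[Bou] J. Bourgain, *Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity*, Lecture Notes in Math. 2050 (2012).

[CG] S. S. Chen, L. Greenberg, *Hyperbolic spaces*, in Contributions to Analysis, Academic Press (1974).

[GL] Y. Guivarc'h, Y. Le Jan, *Asymptotic winding of the geodesic flow on modular surfaces and continued fractions*, Ann. Sci. École Norm. Sup. 26 (1993).

[GT] I. Gekhtman, G. Tiozzo, *Entropy and drift for Gibbs measures on geometrically finite manifolds*, Trans. Amer. Math. Soc. 373 (2020).

[Ka] V. Kaimanovich, *The Poisson formula for groups with hyperbolic properties*, Ann. of Math. 152 (2000).

[KL] V. Kaimanovich, V. Le Prince, *Matrix random products with singular harmonic measure*, Geom. Dedicata 150 (2011).

[KPW] Y. Kifer, Y. Peres, B. Weiss, *A dimension gap for continued fractions with independent digits*, Israel J. Math. 124 (2001).

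[KT] P. Kosenko, G. Tiozzo, *Singularity of harmonic measure for finitely supported random walks*, arXiv:2609.19115.

[KZ1] D. M. Kim, A. Zimmer, *A note on the singularity conjecture for infinite covolume discrete subgroups*, arXiv:2508.05756.

[KZ2] D. M. Kim, A. Zimmer, *Rigidity for Patterson–Sullivan systems with applications to random walks and entropy rigidity*, arXiv:2505.16556.

[MT] J. Maher, G. Tiozzo, *Random walks on weakly hyperbolic groups*, J. Reine Angew. Math. 742 (2018).

[Ra] A. Rapaport, *A dimension gap for continued fractions with independent digits – the non stationary case*, arXiv preprint (2017).

[Ro] T. Roblin, *Ergodicité et équidistribution en courbure négative*, Mém. Soc. Math. Fr. 95 (2003).

[RT] A. Randecker, G. Tiozzo, *Cusp excursion in hyperbolic manifolds and singularity of harmonic measure*, J. Mod. Dyn. 17 (2021).

[Sa] K. Sakamoto, *Singularity of harmonic measure on Poisson–Voronoi tessellations in hyperbolic spaces*, arXiv:2610.40067.

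[Si] M. Silverstein, *Classification of stable symmetric Markov chains*, Indiana Univ. Math. J. 24 (1974).

[Ta] R. Tanaka, *Dimension of harmonic measures in hyperbolic spaces*, Ergodic Theory Dynam. Systems 39 (2019).
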